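# Sturm–Hurwitz theorems on manifolds: Yau's lower bound for sums of eigenfunctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a linear combination of Laplace eigenfunctions with frequencies at least $k$ on a closed $n$-manifold. We prove that $f$ changes sign on a set of $(n-1)$-dimensional measure at least $ck$ in two situations. In the first, the metric is smooth, the number of frequencies is bounded, and their sizes are arbitrary. In the second, the metric is analytic, the ratio of the frequencies is bounded, and their number is arbitrary. The constants do not depend on the coefficients. For a single frequency these are the lower bounds of Logunov and of Donnelly–Fefferman in Yau's conjecture.

## 1. Introduction

Let $M$ be a closed connected smooth Riemannian manifold of dimension $n\ge2$. A real solution of $-\Delta\phi=k^2\phi$ has *frequency* $k$. For a real function $f$, write
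$$Z_f=\{f=0\},\qquad \Sigma_f=\overline{\{f>0\}}\cap\overline{\{f<0\}}\subset Z_f .$$

The Sturm–Hurwitz theorem says that a trigonometric polynomial whose frequencies are all at least $k$ changes sign at least $2k$ times, whatever its coefficients. The corresponding statement on $M$ would be
$$\mathcal H^{n-1}(Z_f)\ge ck. \tag{1}$$

### Previous results

*One eigenfunction.* Here (1) is the lower bound in Yau's conjecture. It is due to Brüning [Br] and Yau on surfaces, to Donnelly and Fefferman [DF] for analytic metrics, and to Logunov [Lo] for smooth metrics.

*Existence of zeros of sums.* Kozma and Oravecz [KO], Decio [De] and Steinerberger [S2] bounded the radius of a zero-free ball. In [S2] Steinerberger posed Decio's question whether a sum with frequencies $k_1,\dots,k_m$ vanishes in every ball of radius $C_M\sum 1/k_j$. Mukherjee [Mu] recently proved that it does. This gives no bound on measure, because a sum of two eigenfunctions can have isolated zeros and arbitrarily small nodal components. Decio notes that this appears to be "an essential difficulty in obtaining lower measure bounds for the zero set, even in two dimensions".

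*Measure of zero sets of sums.* Steinerberger [S1] introduced an approach by optimal transport, developed in [SS, CMO, CF, DPF]. The best resulting bound that I know is
$$\mathcal H^{n-1}(Z_f)\ge ck\,\|f\|_1/\|f\|_\infty .$$
The ratio of norms can be arbitrarily small for two frequencies with $k$ fixed. It can be of order $k^{-n}$ for frequencies in $[k,2k]$. In the other direction, $\mathcal H^{n-1}(Z_f)\le CK$ if the metric is analytic and the frequencies are at most $K$ (Lin [Li], Jerison–Lebeau [JL]).

### New results

**Theorem 1.** There are constants $C_M$ and $c_{M,m}>0$ with the following property. Let $f=\phi_1+\dots+\phi_m$, where the $\phi_j$ are nonzero eigenfunctions with frequencies $0<k_1<\dots<k_m$. Then
$$\mathcal H^{n-1}(\Sigma_f)\ge c_{M,m}\,k_1 .$$
Moreover, with $R=C_M\sum_j 1/k_j$, every $x\in M$ satisfies
$$\mathcal H^{n-1}(\Sigma_f\cap B(x,R))\ge c_{M,m}R^{n-1}.$$

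So every ball in the Decio–Steinerberger question contains a definite amount of nodal hypersurface.

**Theorem 2.** Let $M$ and its metric be real analytic. Let $f\ne0$ be any linear combination of eigenfunctions with frequencies in $[k,Ak]$, where $k>0$ and $A\ge1$. Then
$$\mathcal H^{n-1}(\Sigma_f)\ge\frac{c_M\,k}{(A\log 2A)^n},\qquad \operatorname{vol}\{\pm f>0\}\ge\frac{c_M}{(A\log 2A)^n}.$$

Together with the known upper bound, this gives $\mathcal H^{n-1}(Z_f)\asymp k$ for *every* nonzero function with spectrum in $[k,2k]$.

Section 6 shows that (1) fails if neither $m$ nor $A$ is bounded. It also shows that the volume bound in Theorem 2 is sharp up to the logarithm.

### Methods

For Theorem 1 we remove frequencies one at a time by positive averages, as in [KO, S2, Mu]. If $\Sigma_f$ is small, then the zero set of an average of $f$ is small only when viewed at the averaging scale. Logunov's theorem says nothing at a finite resolution, even for harmonic functions.

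We prove a substitute, Proposition 8, whose error term gains a power of the resolution. That gain lets us carry a polynomial growth bound across arbitrarily large gaps between frequencies. The descent behind it is a variant of Logunov's extremal argument. Fractional powers of growth quantities also appear in the work of Logunov–Priya–Sartori [LPS] and Wang [W] on Euclidean harmonic functions. We do not use their nodal bounds, or that of [Lo].

For Theorem 2 we divide $f$ by a Christoffel function of the weight $|f|$. This preserves signs, nearly preserves the spectral gap, and makes the $L^1$ and $L^\infty$ norms comparable.

## 2. Local estimates

In Sections 2–4, constants depend only on $M$, $m$ and explicitly fixed parameters. Fix $r_0=r_0(M)$ small. In particular, normal coordinates are 2-bi-Lipschitz on balls of radius $1000r_0$.

Let $\kappa$ be the first positive zero of the Bessel function $J_{n/2}$. For $0<\rho\le r_0$, let $\mathcal F(\rho)$ be the set of nonzero sums of at most $m$ eigenfunctions with frequencies at most $\kappa/\rho$. In Sections 2 and 3, $g\in\mathcal F(\rho)$.

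The function $g$ cannot vanish on an open set: apply polynomials in $\Delta$ and use unique continuation for each component. Put
$$S(x,r)=\log\sup_{B(x,r)}|g|,\qquad N(x,r)=S(x,2r)-S(x,r).$$
If $d(z,z')\le s$, then $S(z',s)\le S(z,s)+N(z,s)$. Chaining gives
$$S(x,R)\le S(y,s)+\frac{4R}{s}\sup_{z\in B(x,R)}N(z,s)\qquad(y\in B(x,R),\ s\le R). \tag{2}$$

We have $Pg=0$ for an operator $P=\prod_{j=1}^m(\Delta+\lambda_j)$ with $0\le\lambda_j\le\kappa^2/\rho^2$. Rescaled interior elliptic estimates give, for $r\le10\rho$ and $1<\vartheta\le2$,
$$r^i\sup_{B(x,r)}|\nabla^ig|\le C_{i,\vartheta}\,r^{-n}\int_{B(x,\vartheta r)}|g|. \tag{3}$$

The first lemma uses a test function in the manner of [De].

**Lemma 3.** There is $N_0\ge1$ such that, if $r\le\rho$ and $N(x,r)\ge N_0$, then for both signs
$$\sup_{B(x,4r)}g^\pm\ge c\sup_{B(x,2r)}|g|.$$

*Proof.* Rescale so that $r=1$. Write $B_t=B(x,t)$, $d=d(x,\cdot)$ and $w=(16-d^2)_+$. For $p>2m$,
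$$P(w^p)=w^{p-2m}\big(p^{2m}(2d)^{2m}+O(p^{2m-1})\big).$$
Fix $p$ so large that $P(w^p)\ge w^{p-2m}$ on $B_4\setminus B_1$. Since $\int gP(w^p)=0$ and $|g|=g+2g^-$,
$$\int_{B_3\setminus B_1}|g|\le\int_{B_4\setminus B_1}(g+2g^-)P(w^p)\le C\Big(\sup_{B_1}|g|+\sup_{B_4}g^-\Big).$$
By (3), $\sup_{B_2}|g|\le C(\sup_{B_1}|g|+\sup_{B_4}g^-)$. For large $N_0$ the first term on the right can be absorbed. The same argument applies to $-g$. ∎

Call $B(x,r)$ *wild* if $r\le\rho$ and $N(x,r)\ge N_0$. Call $B(x,t)$ *$\eta$-balanced* if it contains two balls of radius $\eta t$, with $g>0$ on one and $g<0$ on the other. Lemma 3 and the gradient bound in (3) show that
$$B(x,r)\text{ wild and }S(x,5r)-S(x,r)\le L\ \Longrightarrow\ B(x,5r)\text{ is }\eta(L)\text{-balanced}. \tag{4}$$

Next consider $u(\cdot,t)=\cosh(t\sqrt{-\Delta})g$. It is harmonic on $M\times\mathbb R$ and equals $g$ at $t=0$.

**Lemma 4.** For all $s>0$,
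$$|u(y,t)|\le C(1+|t|/s)^{2m}e^{C|t|/\rho}\sup_{B(y,s)}|g|.$$

*Proof.* Let $G(\lambda)=\cosh(t\sqrt\lambda)$. Newton's interpolation formula gives
$$u(\cdot,t)=\sum_{i=0}^{m-1}G[\lambda_1,\dots,\lambda_{i+1}]\prod_{l\le i}(-\Delta-\lambda_l)\,g .$$
The power series shows that $0\le G^{(i)}(\lambda)\le t^{2i}G(\lambda)$ for $\lambda\ge0$. So the $i$-th divided difference is at most $t^{2i}e^{\kappa|t|/\rho}$. For $s\le\rho$, (3) bounds the product at $y$ by $Cs^{-2i}\sup_{B(y,s)}|g|$. For $s>\rho$, use the case $s=\rho$ and absorb the polynomial factor into the exponential. ∎

**Lemma 5.** Let $r,R\le20r_0$.

(a) If $s\le r/2$, then $N(y,s)\le C(N(y,r)+1+r/\rho)$.

(b) If $0<\sigma\le\frac12$, $d(x,y)\le(1-\sigma)R$ and $s\le\sigma R/4$, then
$$N(y,s)\le C_\sigma\big(N(x,R/2)+1+R/\rho\big).$$

*Proof.* (a) Let $e^{h(t)}$ be the root mean square of $u$ on the sphere of radius $t$ about $(y,0)$. By Garofalo–Lin [GL], the frequency function $\beta\ge0$ of $u$ satisfies $|th'(t)-\beta(t)|\le C$, and $\beta(t)\le C\beta(t')$ for $t\le t'$. Local boundedness of harmonic functions and Lemma 4 give
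$$S(y,t/1.1)-C\le h(t)\le S(y,1.1t)+C(1+t/\rho).$$
With $E=1+r/\rho$, it follows that
$$N(y,s)\le h(2.2s)-h(s/1.1)+CE\le C\beta(1.1r)+CE,$$
$$c\beta(1.1r)\le h(2r/1.1)-h(1.1r)+C\le N(y,r)+CE.$$

(b) Put $r=\sigma R/2$. For $d(x,z)\le(1-\sigma)R$, let $e(z)=S(x,R)-S(z,r)$, so that $e(z)\ge N(z,r)$. If $z'$ is another such point and $d(z,z')\le r/2$, then (a) gives
$$e(z')\le e(z)+N(z,r/2)\le C(e(z)+1+R/\rho).$$
At a maximum point of $|g|$ on $\overline{B(x,R/2)}$ we have $e\le N(x,R/2)$. We reach $y$ from this point in $O(1/\sigma)$ steps. This bounds $N(y,r)$, and (a) then bounds $N(y,s)$. ∎

We also use the following theorem of Logunov and Malinnikova [LM, Theorem 2.1].

**Propagation of smallness.** Let $u$ solve a uniformly elliptic equation $\operatorname{div}(a\nabla u)=0$ with symmetric Lipschitz coefficients in a bounded domain $\Omega$. Let $E,K\Subset\Omega$, with $|E|>0$. Then
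$$\sup_K|u|\le C\big(\sup_E|u|\big)^\gamma\big(\sup_\Omega|u|\big)^{1-\gamma}. \tag{5}$$
The constants $C$ and $\gamma\in(0,1)$ depend only on $\Omega$, the ellipticity and Lipschitz constants, and lower bounds for $|E|$ and $\operatorname{dist}(E\cup K,\partial\Omega)$.

## 3. A nodal inequality at finite resolution

For a Borel measure $\mu$ on $M$ and a wild ball $B(x,r)$, define
$$D(x,r)=\frac{\mu(B(x,10r))}{N(x,r)^{1/2}\,r^{n-1}}.$$

**Proposition 6 (descent).** There are constants $N_1$ and $\eta,\tau\in(0,1)$, independent of $\mu$, such that every wild ball with $D(x,r)<\infty$ satisfies one of the following.

(i) $N(x,r)\le N_1$ and $B(x,5r)$ is $\eta$-balanced.

(ii) There is a wild ball $B(y,s)$ with $\tau r\le s\le r/2$, $B(y,10s)\subset B(x,10r)$ and $D(y,s)\le D(x,r)/4$.

*Proof.* Write $N=N(x,r)$ and normalize $g$ so that $S(x,r)=0$. If $N(y,r/2)\ge4^{n+1}N$ for some $y\in B(x,5r)$, then (ii) holds with $s=r/2$. Otherwise (2) gives
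$$S(x,5r)\le C_1N. \tag{6}$$
If $N\le N_1$, then (i) follows from (4).

So assume (6) and $N>N_1$. Put $\tau=2^{-L}$ and $s=\tau r$. We choose the integer $L\ge2$ large first, and then $N_1$ large in terms of $L$. The constants $c,C$ below depend on neither.

*Step 1: $S(y,s)>N/2$ on a subset of $B(x,3r)$ of volume at least $cr^n$.*

Let $x'$ maximize $|g|$ on $\overline{B(x,2r)}$. Then $N\le S(x',t)\le C_1N$ for $0<t\le r$. We will apply (5), after rescaling, with
$$\Omega=B(x',2t)\times(-2t,2t),\qquad K=B(x',t)\times\{0\},\qquad E=E_0\times(-t,t),$$
where $E_0$ fills at least half of $B(x',t)$. The exponent $\gamma$ does not depend on $t$ or $E_0$.

By pigeonholing among the radii $3^{-i}r$, choose $t\in[cr,r/3]$ with
$$S(x',3t)\le S(x',t)+\gamma N/4.$$
Suppose that $E_0=\{y\in B(x',t):S(y,s)\le N/2\}$ fills at least half of $B(x',t)$. By Lemma 4, $\log|u|\le N/2+CL$ on $E$ and $\log|u|\le S(x',3t)+C$ on $\Omega$. Thus (5) gives
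$$S(x',t)\le\gamma(N/2+CL)+(1-\gamma)\big(S(x',t)+\gamma N/4\big)+C.$$
Hence $N\le S(x',t)\le 3N/4+CL$, which is false for large $N_1$. This proves Step 1.

*Step 2: the total oscillation is large.*

Write $[a]=\min(\max(a,0),N)$, and set
$$\psi(y)=[S(y,3s/2)],\qquad \omega(y)=[S(y,2s)]-[S(y,s)]\le N(y,s).$$
The oscillation of $\psi$ on $B(y,s/2)$ is at most $\omega(y)$. Mollify $\psi$ at scale $s/4$ in normal coordinates at $x$. The result $\tilde\psi$ satisfies $|\tilde\psi-\psi|\le\omega$ and $|\nabla\tilde\psi|\le C\omega/s$.

Now $\psi=0$ on $B(x,r/2)$, while $\psi\ge N/2$ on the set from Step 1. The Poincaré inequality for $\tilde\psi$ yields
$$cNr^n\le\inf_{a\in\mathbb R}\int_{B(x,3r)}|\psi-a|\le\frac{Cr}{s}\int_{B(x,3r)}\omega. \tag{7}$$

*Step 3: $\omega\le CN/L$ on $B(x,3r)$.*

If $\omega(y)>0$, then $S(y,2s)>0$. By (6),
$$\sum_{i=1}^LN(y,2^is)=S(y,2r)-S(y,2s)\le C_1N.$$
One term is at most $C_1N/L$. Lemma 5(a) gives $N(y,s)\le C(N/L+1)\le CN/L$, provided $N_1\ge L$.

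*Step 4: averaging.*

Let $W=\{y\in B(x,3r):N(y,s)\ge N_0\}$. The complement of $W$ contributes at most $CN_0r^n$ to the last integral in (7). For large $N_1$ we therefore have $\int_W\omega\ge cNsr^{n-1}$.

By Step 3, $\omega(y)\le(CN/L)^{1/2}N(y,s)^{1/2}$. Hence
$$\int_WN(y,s)^{1/2}\,dy\ge c\sqrt{LN}\,s\,r^{n-1}.$$
On the other hand, Fubini's theorem gives
$$\int_W\mu(B(y,10s))\,dy\le Cs^n\mu(B(x,10r)).$$
So some $y\in W$ has $D(y,s)\le CL^{-1/2}D(x,r)$. For large $L$ this is (ii). ∎

Let $0\le\delta\le r_0$. We say that $\mu$ *sees $g$ at resolution $\delta$* in either of these cases:

- $\delta=0$ and $\mu=\mathcal H^{n-1}|_{\Sigma_g}$;
- $\delta>0$ and $\mu(B(z,\delta))\ge\varepsilon_0\delta^{n-1}$ for every zero $z$ of $g$.

The constants $c,C$ in the rest of this section may depend on $\varepsilon_0>0$.

**Lemma 7.** Suppose $\mu$ sees $g$ at resolution $\delta$. If $B(x,t)$ is $\eta$-balanced and $t\le5r_0$, then $\mu(B(x,t+\delta))\ge c_\eta t^{n-1}$.

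*Proof.* In normal coordinates at $x$, the ball contains two Euclidean balls of radius $\eta t/2$ on which $g$ has opposite signs. Join their corresponding points by parallel segments. The closures of $\{g>0\}$ and $\{g<0\}$ cover $M$, so each segment meets $\Sigma_g$.

If $\delta=0$, project along the segments. If $\delta>0$, choose at least $c(\eta t/\delta)^{n-1}$ segments whose lines are $4\delta$-separated, and a zero on each. The balls of radius $\delta$ about these zeros are disjoint, and we add their masses. ∎

**Proposition 8.** There is $b=b(M,m)>0$ with the following property. Suppose $\mu$ sees $g$ at resolution $\delta$, and let $r>0$ satisfy $\delta\le r\le\rho$. Put $\theta=r^{1-n}\mu(B(x,10r))$. Then
$$N(x,r)\le C(1+\theta)^2\Big(1+(\delta/r)^b\,N(x,10r)\Big).$$

*Proof.* We may assume that $B(x,r)$ is wild and $\theta<\infty$. Lemma 5(b), with $R=20r$ and $\sigma=\frac12$, gives
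$$N(y,s)\le N_*:=C(N(x,10r)+1)\qquad(y\in B(x,10r),\ s\le2r).$$
Apply Proposition 6 repeatedly. Stop when (i) holds or the radius is less than $\delta/\tau$. The ball $B(y,s)$ reached after $J$ steps satisfies $s\ge\max(\delta,\tau^Jr)$ and
$$D(y,s)\le4^{-J}\theta\,N(x,r)^{-1/2}. \tag{8}$$

The process stops. This is clear if $\delta>0$. If $\delta=0$, every ball after the first has $S(y,5s)-S(y,s)\le3N_*$. By (4) and Lemma 7, $D(y,s)\ge c(N_*)>0$, which contradicts (8) for large $J$.

Suppose we stop because (i) holds. Then Lemma 7 gives $D(y,s)\ge c$, and (8) gives $N(x,r)\le C\theta^2$.

Suppose instead that $\delta\le s<\delta/\tau$. By Lemma 3, $g$ has a zero in $B(y,4s)$. Hence $\mu(B(y,10s))\ge cs^{n-1}$ and $D(y,s)\ge cN_*^{-1/2}$. Define $b$ by $\tau^b=1/16$. Since $\tau^{J+1}<\delta/r$, we have $16^{-J}\le16(\delta/r)^b$. Now (8) gives $N(x,r)\le C\theta^2(\delta/r)^bN_*$. ∎

## 4. Proof of Theorem 1

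Let $\Phi(s)=c_ns^{-n/2}J_{n/2}(s)$, normalized by $\Phi(0)=1$. Thus $\Phi>0$ on $[0,\kappa)$ and $\Phi(\kappa)=0$. Put $T_r=\Phi(r\sqrt{-\Delta})$. The next lemma is in [Mu]; we include a short proof.

**Lemma 9.** If $r_0$ is small and $r\le r_0$, then $T_rv(x)$ is the integral of $v$ against a probability measure on $B(x,r)$ with density at least $cr^{-n}$.

*Proof.* Let $\chi^a(s)=s_+^a/\Gamma(a+1)$, continued analytically in $a$ as a distribution. Poisson's formula for the Bessel function reads
$$T_r=c\,r^{-n}\int_0^r\chi^{(n-1)/2}(r^2-t^2)\cos(t\sqrt{-\Delta})\,dt.$$
For small $t$ and a fixed large $J$, the Hadamard parametrix [Be] gives the wave kernel as
$$\sum_{\nu=0}^Ja_\nu(x,y)\,|t|\,\chi^{\nu-(n+1)/2}(t^2-d^2)+O(1).$$
Here $d=d(x,y)$, the $a_\nu$ are smooth, and $a_0(x,x)>0$. The kernel vanishes for $d>|t|$.

Integrate in the variable $t^2$, using $\chi^a*\chi^{a'}=\chi^{a+a'+1}$. The kernel of $T_r$ vanishes for $d>r$, and for $d<r$ it equals
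$$c\,r^{-n}\Big(\sum_\nu a_\nu\chi^\nu(r^2-d^2)+O(r^n)\Big)=c\,r^{-n}\big(a_0+O(r^2)\big).$$
Finally, $T_r1=1$. ∎

Let $\mu=\mathcal H^{n-1}|_{\Sigma_f}$. We choose radii in one of two ways.

- **Case I:** $3\kappa\sum1/k_j\le r_0$. Put $\rho_j=\kappa/k_j$.
- **Case II:** $3\kappa\sum1/k_j>r_0$. Put $\rho_j=\min(\kappa/k_j,\ r_0/(3m))$.

Define
$$t_j=3\sum_{i\ge j}\rho_i\le r_0,\qquad t_{m+1}=0,\qquad g_m=f,\qquad g_{j-1}=T_{\rho_j}g_j .$$
The $\rho_j$ are nonincreasing, so $3\rho_j\le t_j\le3m\rho_j$.

We have $g_j\in\mathcal F(\rho_j)$ for $j\ge1$. Indeed, if $k_i>\kappa/\rho_j$, then $i>j$ and $\rho_i=\kappa/k_i$, so $\phi_i$ has been removed. The coefficient of $\phi_1$ is nonzero because $\rho_ik_1<\kappa$ for $i\ge2$.

Write $S_j,N_j$ for the quantities $S,N$ of $g_j$. We prove two statements by downward induction on $j$. Their constants do not depend on $f$ or its frequencies.

**$(G_j)$** For each $\sigma\in(0,1)$ there are $\varepsilon,C>0$ and $p\ge1$ with the following property. Suppose that $R\ge\rho_j$, that $(1+\sigma)R+t_{j+1}\le r_0$, and that
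$$\mu\big(B(x,(1+\sigma)R+t_{j+1})\big)\le\varepsilon R^{n-1}. \tag{9}$$
Then $S_j(x,R)-S_j(y,\rho_j)\le C(R/\rho_j)^p$ for all $y\in B(x,R)$.

**$(H_j)$** There are $\varepsilon_j,c>0$ such that
$$\mu(B(x,t_j))<\varepsilon_jt_j^{n-1}\quad\Longrightarrow\quad|g_{j-1}(x)|\ge c\sup_{B(x,\rho_j)}|g_j|>0.$$

Fix $j$. If $j<m$, assume $(G_{j+1})$ and $(H_{j+1})$. Put $\delta=t_{j+1}$. Then $\mu$ sees $g_j$ at resolution $\delta$: this holds by definition if $j=m$, and by $(H_{j+1})$ otherwise.

### Proof of $(G_j)$

Put $q=R/\rho_j\ge1$ and $s_i=10^{-i}\sigma\rho_j/20$. By (2), it suffices to find constants $J,p'$ such that
$$N_j(y,s_J)\le Cq^{p'}\qquad\text{for all }y\in B(x,R). \tag{10}$$
Take $\varepsilon\le1$. For $y\in B(x,R)$, (9) gives
$$s_i^{1-n}\mu(B(y,10s_i))\le C_iq^{n-1}. \tag{11}$$
If $j=m$, then $\delta=0$, and Proposition 8 gives (10) with $J=0$.

Let $j<m$, and put $\Gamma=\rho_j/\rho_{j+1}\ge1$. We first prove a bound that depends on the gap $\Gamma$, and then remove this dependence.

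*A bound depending on $\Gamma$.* For small $\varepsilon$, some $z\in B(x,R/2)$ satisfies the hypothesis of $(H_{j+1})$. Otherwise, integrating over $z$ would give
$$\mu(B(x,R/2+\delta))\ge cR^n/\delta\ge c'R^{n-1},$$
contrary to (9).

Let $R'=(1+\sigma/4)R$ and $R''=R'+\rho_{j+1}$. Then
$$(1+\sigma/4)R''+t_{j+2}\le(1+\sigma)R+t_{j+1}.$$
So for small $\varepsilon$ we can apply $(G_{j+1})$ with radius $R''$ and parameter $\sigma/4$. Let $p$ be its exponent. Using Lemma 9, then $(G_{j+1})$, then $(H_{j+1})$, we obtain
$$S_j(x,R')\le S_{j+1}(x,R'')\le S_{j+1}(z,\rho_{j+1})+C(q\Gamma)^p\le\log|g_j(z)|+C(q\Gamma)^p .$$
Thus $N_j(x,R'/2)\le C(q\Gamma)^p$. Since $(1-\sigma/5)R'\ge R$, Lemma 5(b) gives
$$N_j(y,s_i)\le C(q\Gamma)^p\qquad(y\in B(x,R),\ i\ge0). \tag{12}$$

*Removing $\Gamma$.* Fix an integer $J$ with $bJ\ge p$. If $s_J<\delta$, then $\Gamma\le C$, and (12) already gives (10).

Otherwise $\delta/s_i\le\min(1,C/\Gamma)$ for $i\le J$. Proposition 8 and (11) give
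$$N_j(y,s_i)\le Cq^{2n-2}\big(1+\Gamma^{-b}N_j(y,s_{i-1})\big)\qquad(1\le i\le J).$$
Iterating and using (12), we get
$$N_j(y,s_J)\le Cq^{(2n-2)J}\big(1+\Gamma^{-bJ}(q\Gamma)^p\big)\le Cq^{(2n-2)J+p}.$$
This proves (10), and hence $(G_j)$.

### Proof of $(H_j)$

For small $\varepsilon_j$, we can apply $(G_j)$ with $R=2\rho_j$ and $\sigma=\frac12$. Multiply $f$ by a real constant so that
$$\sup_{B(x,\rho_j)}g_j=\sup_{B(x,\rho_j)}|g_j|=1.$$
Then $|g_j|\le C$ on $B(x,2\rho_j)$. By (3), $|\nabla g_j|\le C/\rho_j$ on $B(x,3\rho_j/2)$. So $g_j\ge\frac12$ on a fixed fraction of $B(x,\rho_j)$, and Lemma 9 gives $T_{\rho_j}g_j^+(x)\ge c_1$.

Suppose that $g_j\le-c_1/2$ somewhere in $B(x,\rho_j)$. Then $B(x,2\rho_j)$ is $\eta$-balanced for a fixed $\eta$, and Lemma 7 gives $\mu(B(x,t_j))\ge c\rho_j^{n-1}$. This is impossible for small $\varepsilon_j$.

Therefore $T_{\rho_j}g_j^-(x)\le c_1/2$, and $g_{j-1}(x)\ge c_1/2$. This completes the induction.

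### Conclusion

By $(H_1)$, we have $\mu(B(x,t_1))\ge\varepsilon_1t_1^{n-1}$ at every zero $x$ of $g_0$. Take
$$C_M=3\kappa\max(1,\ 2\operatorname{diam}M/r_0).$$

In Case I, $g_0\equiv0$ and $t_1=3\kappa\sum1/k_j$, so the local bound holds at every $x$. Integrating over $x$ gives $\mu(M)\ge c/t_1\ge c'k_1$.

In Case II, $k_1<3\kappa m/r_0$ and $t_1\ge r_0/m$. The function $g_0$ has mean zero, so it has a zero. Hence $\mu(M)\ge c$. Here $B(x,R)=M$, and both $k_1$ and $R$ are bounded in terms of $M$ and $m$. Both assertions follow. ∎

## 5. Proof of Theorem 2

Constants now depend only on $M$. Put $K=Ak$. We may assume that $k$ is at least the first positive frequency of $M$.

### Analytic preliminaries

Embed $M$ analytically in a Euclidean space. Let $U$ be a small relatively compact neighbourhood of $M$ in its complexification. Write $\|F\|_U=\sup_U|F|$; all other norms are taken on $M$. We use three standard facts, in which $F$ is bounded and holomorphic on $U$.

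**(F1)** If $v$ has frequencies in $[0,\Lambda]$, then it extends holomorphically to $U$, with $\|v\|_U\le Ce^{C\Lambda}\|v\|_2$. This is analytic regularity for the harmonic function $\cosh(t\sqrt{-\Delta})v$; see [DF, JL].

**(F2)** There is $a>0$ such that $\|e^{a\sqrt{-\Delta}}F\|_2\le C\|F\|_U$. This follows from the Cauchy estimates $\|\Delta^jF\|_\infty\le C^{2j}(2j)!\,\|F\|_U$ and the series for $\cosh$.

**(F3)** If $r$ is small and $\operatorname{dist}(z,M)\le r$, then $|F(z)|\le\|F\|_\infty^{1-C_0r}\|F\|_U^{C_0r}$. This is the two-constants theorem, applied in a chart to a half-disc whose diameter lies in $M$.

Suppose that $\|F\|_U\le e^L\|F\|_\infty$ with $L\ge1$. Then (F3) with $r=c/L$ and Cauchy's estimate give $\|\nabla F\|_\infty\le CL\|F\|_\infty$. Integrating near a maximum point of $|F|$ yields
$$\|F\|_\infty\le CL^n\|F\|_1. \tag{13}$$

Normalize $\|f\|_\infty=|f(x_0)|=1$. By (F1), $\|f\|_U\le e^{CK}$.

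The zero set of $f$ has volume zero, so the essential boundary of $\{f>0\}$ lies in $\Sigma_f$. The perimeter of $\{f>0\}$ is therefore at most $\mathcal H^{n-1}(\Sigma_f)$.

We will choose $\varepsilon>0$ small, and then $C_2$ large.

### The case $k\le C_2\log2A$

By (13), $\|f\|_1\ge cK^{-n}$. Since $\int f=0$, both sign sets have volume at least $cK^{-n}$. The isoperimetric inequality gives
$$\mathcal H^{n-1}(\Sigma_f)\ge cK^{1-n}\ge ckK^{-n}.$$
As $K\le C_2A\log2A$, the theorem follows in this case.

### The case $k>C_2\log2A$

Put $\ell=\lfloor\varepsilon k/\log2A\rfloor$. If $C_2\ge2/\varepsilon$, then
$$1\le\frac{\varepsilon k}{2\log2A}\le\ell\le K.$$

Let $y:M\to\mathbb R^n$ be the orthogonal projection onto the tangent plane at $x_0$, with $y(x_0)=0$. It extends to a bounded holomorphic map on $U$. Near $x_0$ it has a holomorphic inverse $\iota$, defined on a complex ball of uniform radius, with $|\iota(w)-x_0|\le2|w|$.

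Let $V$ be the space of real polynomials in $y$ of degree at most $\ell$. Its dimension is $d=\binom{\ell+n}{n}\ge c\ell^n$. For $p\in V$, let $[p]$ be the maximum modulus of the polynomial on the unit sphere of $\mathbb C^n$. Then $\|p\|_U\le C^\ell[p]$.

Put $E=\ell\log(2K/\ell)$. Our choice of $\ell$ gives
$$c\ell\le E\le C\varepsilon\log(1/\varepsilon)\,k\le CK. \tag{14}$$

**Lemma 10.** For every $p\in V$,
$$\|fp^2\|_\infty\le CK^n\int|f|p^2,\qquad \|p\|_U^2\le CK^ne^{CE}\int|f|p^2.$$

*Proof.* Normalize $[p]=1$ and put $F=fp^2$. Then $\|F\|_U\le e^{CK}$. We need a lower bound for $\|F\|_\infty$.

Choose a unit vector $w\in\mathbb C^n$ with $|p(w)|=1$. Let $r=c\ell/K$, with $c$ small. For any $\alpha\in\mathbb C$, the mean of $\log|\zeta-\alpha|$ over $|\zeta|=r$ is
$$\log\max(r,|\alpha|)\ge\log(r/2)+\log|1-\alpha|.$$
Factoring the polynomial $\zeta\mapsto p(\zeta w)$, we see that the mean of $\log|p(\zeta w)|$ over this circle is at least $\ell\log(r/2)$.

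By subharmonicity, the mean of $\log|f(\iota(\zeta w))|$ is at least $\log|f(x_0)|=0$. So some $z$ within distance $2r$ of $x_0$ has $|F(z)|\ge(r/2)^{2\ell}$. By (F3),
$$(r/2)^{2\ell}\le\|F\|_\infty^{1-2C_0r}e^{CKr}.$$
Since $Kr\le\ell$ and $2C_0r\le\frac12$, this gives $\|F\|_\infty\ge e^{-CE}$.

By (14), $\|F\|_U\le e^{CK}\|F\|_\infty$, so (13) proves the first inequality. The second follows from the first, because $\|p\|_U^2\le C^{2\ell}\le e^{CE}\|F\|_\infty$. ∎

Let $p_1,\dots,p_d$ be an orthonormal basis of $V$ in $L^2(|f|\,d\mathrm{vol})$. Set
$$Q=\sum_{i=1}^dp_i^2,\qquad G=fQ.$$
Then $Q(x)=\max\{p(x)^2:p\in V,\ \int|f|p^2=1\}$. This is positive because $1\in V$, so $G$ has the same sign as $f$. Orthonormality and Lemma 10 give
$$\|G\|_1=d,\qquad \|G\|_\infty\le CK^n,\qquad \|Q\|_U\le CdK^ne^{CE}. \tag{15}$$

We next show that $G$ is almost orthogonal to low frequencies. Let $v$ have frequencies in $[0,\varepsilon k]$. The frequencies of $f$ are at least $k$, so (F1), (F2) and (15) give
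$$\Big|\int Gv\Big|=|\langle f,Qv\rangle|\le Ce^{-ak}\|Qv\|_U\le CdK^ne^{-ak+CE+C\varepsilon k}\|v\|_2 .$$
By (14), we can fix $\varepsilon$ so that the exponent is at most $-ak/2$. Also $K^n\le k^ne^{nk/C_2}$ and $k\ge C_2\log2$. Taking $C_2$ large, we obtain
$$\Big|\int Gv\Big|\le\frac d2\,\operatorname{vol}(M)^{-1/2}\|v\|_2. \tag{16}$$

*The volume bound.* Taking $v=1$ in (16) gives $\int G^\pm\ge d/4$. By (15),
$$\operatorname{vol}\{\pm f>0\}\ge cd/K^n\ge c(A\log2A)^{-n}.$$

*The nodal bound.* Let $s=\operatorname{sign}f$ and $h=1/(\varepsilon k)$. Put $v=\chi(h\sqrt{-\Delta})s$, where $\chi\in C_c^\infty(-1,1)$ is even, $0\le\chi\le1$ and $\chi(0)=1$.

The kernel of $\chi(h\sqrt{-\Delta})$ has integral one in each variable. It obeys the standard bound $Ch^{-n}(1+\operatorname{dist}(x,x')/h)^{-n-2}$. The Poincaré inequality on balls gives, for every $t>0$,
$$\iint_{\operatorname{dist}(x,x')\le t}|s(x)-s(x')|\,dx\,dx'\le Ct^{n+1}\mathcal H^{n-1}(\Sigma_f).$$
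Summing over $t=2^ih$ yields $\|s-v\|_1\le Ch\,\mathcal H^{n-1}(\Sigma_f)$.

Since $\|v\|_2\le\operatorname{vol}(M)^{1/2}$, (15) and (16) give
$$d=\int Gs=\int G(s-v)+\int Gv\le CK^nh\,\mathcal H^{n-1}(\Sigma_f)+\frac d2 .$$
Therefore $\mathcal H^{n-1}(\Sigma_f)\ge ckd/K^n\ge ck(A\log2A)^{-n}$. ∎

## 6. Dependence on $m$ and $A$ is necessary

We adapt a construction of Yudin on the torus $(\mathbb R/2\pi\mathbb Z)^n$. For large $L$, choose an even trigonometric polynomial $q>0$ of degree at most $L$ such that
$$\beta:=\frac{\int q(t)\cos t\,dt}{\int q(t)\,dt}\ge1-CL^{-2}.$$
A Jackson kernel plus a small constant has this property. The function
$$F(x)=\prod_{i=1}^nq(x_i)\cdot\sum_{i=1}^n(\cos x_i-\beta)$$
has mean zero. The set $\{F\ge0\}$ is convex, has diameter at most $C/L$, and has boundary $Z_F$.

For an integer $k\ge1$, put $f(x)=F(kx)$. This function has at most $n(L+1)^2$ distinct frequencies, all in $[k,\sqrt n(L+1)k]$. It satisfies
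$$\mathcal H^{n-1}(Z_f)\le CkL^{1-n},\qquad \operatorname{vol}\{f>0\}\le CL^{-n}.$$

Thus (1) fails for unrestricted sums in every dimension $n\ge2$, and the volume bound in Theorem 2 is sharp up to the logarithm.

Three questions remain open here: the optimal dependence on $m$ in Theorem 1, whether the nodal bound in Theorem 2 can be improved to $ckA^{1-n}$, and whether that theorem holds for smooth metrics.
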